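# A Schur–Horn theorem for random vectors and minimax optimality of the Karhunen–Loève basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every covariance operator on a Hilbert space belongs to a random vector whose squared coefficients, in a prescribed orthonormal basis, are almost surely majorized by the eigenvalues. Consequently, the Karhunen–Loève basis is exactly minimax for nonlinear $m$-term approximation over all sources with a given covariance. This settles the distribution-free form of a problem of Mallat and Zeitouni; its Gaussian form remains open. The same theorem yields the best possible constant, namely one, in Olevskii's problem on uniformly bounded orthonormal extensions. We also obtain sharp results for ellipsoids and for maximum cuts.

## 1. Introduction

This paper is concerned with the choice of an orthonormal basis for the nonlinear approximation of a random vector in a real separable Hilbert space $H$. Given an orthonormal basis $e=(e_i)$ and $x\in H$, let

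$$S_m(x,e):=\sup_{\operatorname{card}J\le m}\ \sum_{i\in J}\langle x,e_i\rangle^2$$

be the energy carried by the $m$ largest coefficients of $x$. Keeping these coefficients is the best way to approximate $x$ by $m$ basis vectors. The resulting *$m$-term error* is

$$\sigma_m(x,e):=\bigl(\|x\|^2-S_m(x,e)\bigr)^{1/2}.\tag{1.1}$$

Let $X$ be a centered $H$-valued random vector with $\mathbb E\|X\|^2<\infty$. Its covariance operator $C$ is positive and of trace class, with eigenvalues $\lambda_1\ge\lambda_2\ge\cdots\ge0$. Any orthonormal basis $u=(u_j)$ of eigenvectors of $C$ is called a *Karhunen–Loève basis*. If the retained coefficients must be chosen before $X$ is observed, then $u$ is optimal and the mean square error is $\sum_{j>m}\lambda_j$.

Mallat and Zeitouni [9] asked whether $u$ is still optimal when the coefficients are chosen afterwards. They conjectured that

$$\mathbb E\,\sigma_m(X,u)^2\le \mathbb E\,\sigma_m(X,e)^2\qquad\text{for Gaussian }X\text{ and every }e,\tag{1.2}$$

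and proved this for $m=1$. Litvak and Tikhomirov [8] obtained (1.2) up to a universal constant. Gao, Ji and Liu [4] showed that the expected energy retained by $u$ is optimal up to a factor $1+O(m^{-1/2})$. In the worst-case setting, Donoho [3] proved that the natural basis of an orthosymmetric class achieves the best exponent of decay.

We study the situation in which only the covariance of the source is known. The relevant quantity is then the *maximal risk*

$$R_m(C,e):=\sup\bigl\{\mathbb E\,\sigma_m(X,e)^2: X\text{ centered with covariance }C\bigr\}.$$

We prove that, for every $C$ and every $m$,

$$\min_e R_m(C,e)=R_m(C,u)=\sum_{j>m}\lambda_j.\tag{1.3}$$

The basis $u$ remains minimax if the law of $\|X\|$ is also prescribed and the square is replaced by any nondecreasing loss. The least favourable sources that we construct are not Gaussian in general, so we do not prove (1.2) itself.

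These statements rest on a pathwise version of Schur's theorem that the diagonal of a symmetric matrix is majorized by its spectrum. For every $C$ and every $e$, we find a random vector $X$ with covariance exactly $C$ such that

$$S_k(X,e)\le\lambda_1+\cdots+\lambda_k\qquad\text{for all }k,\text{ almost surely.}\tag{1.4}$$

The case $k=1$ of (1.4) concerns an older question. By a classical theorem of Schur, a sequence of functions on a part of $[0,1]$ of measure less than one extends to an orthonormal system if and only if its Gram matrix has norm at most one. Olevskii [10] asked whether the extension can be chosen uniformly bounded. This leads one to ask whether every matrix $0\le G\le I$ is the Gram matrix of functions bounded by a universal constant (see Kashin [5]). Kashin and Szarek [6] showed that a bound on the diagonal of $G$ is not enough. We obtain an affirmative answer with the constant $1$, which cannot be improved.

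Our proof perturbs a vector while keeping its largest coordinates fixed. This device comes from the work of Pietsch [12] and Stesin [15] on widths and from that of Beck and Fiala [1] on discrepancy. Moving along leading eigenvectors, with the squared norm playing the role of time, is reminiscent of the algorithm of Subag [16]. The additional ingredient here is a concave function of the squared norm which matches the number of fixed coordinates with the spectrum, without any loss.

Section 2 contains the proof of (1.4) and the minimax results. In Section 3, we treat uniformly bounded orthonormal systems, ellipsoids, and binary vectors and cuts.

Eigenvalues are counted with multiplicity, listed in nonincreasing order and completed by zeros if necessary. We put $\Lambda_0:=0$, $\Lambda_k:=\lambda_1+\cdots+\lambda_k$ and $b^+:=\max\{b,0\}$. In $\mathbb R^n$ and $\ell_2$, the standard basis is omitted from the notation $S_k(x,e)$. A random vector $X$ is *symmetric* if $X$ and $-X$ have the same law.

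## 2. Majorization of the squared coefficients

We begin with an inequality for quadratic forms. For $\lambda_1\ge\cdots\ge\lambda_n\ge0$, consider the compact set

$$K(\lambda):=\{x\in\mathbb R^n: S_k(x)\le\Lambda_k,\ k=1,\dots,n\}.$$

**Proposition 1.** *Let $B$ be a real symmetric $n\times n$ matrix with eigenvalues $b_1\ge\cdots\ge b_n$. Then*

$$\max_{x\in K(\lambda)}\langle Bx,x\rangle\ \ge\ \sum_{j=1}^n b_j^+\lambda_j.\tag{2.1}$$

**Proof.** Let $\varphi:[0,\Lambda_n]\to\mathbb R$ be the continuous function with $\varphi(0)=0$ which is affine with slope $b_{k+1}^+$ on $[\Lambda_k,\Lambda_{k+1}]$, for $0\le k<n$. It is nondecreasing and concave, and $\varphi(\Lambda_n)$ is the right-hand side of (2.1). Set

$$\Psi(x):=\langle Bx,x\rangle-\varphi(\|x\|^2),\qquad x\in K(\lambda).$$

Among the maximizers of $\Psi$ on $K(\lambda)$, choose a point $x$ of largest norm, and put $t:=\|x\|^2$. Since $\Psi(x)\ge\Psi(0)=0$, we have $\langle Bx,x\rangle\ge\varphi(t)$. It is therefore enough to prove that $\varphi(t)=\varphi(\Lambda_n)$.

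Assume that $\varphi(t)<\varphi(\Lambda_n)$. Then there is $k\in\{0,\dots,n-1\}$ with

$$\Lambda_k\le t<\Lambda_{k+1}.$$

Moreover, $b_{k+1}>0$, because otherwise $\varphi$ would be constant on $[t,\Lambda_n]$. Thus $b_{k+1}$ is the right derivative of $\varphi$ at $t$, and concavity gives

$$\varphi(s)\le\varphi(t)+b_{k+1}(s-t),\qquad s\in[0,\Lambda_n].\tag{2.2}$$

We first identify directions in which $x$ can be moved inside $K(\lambda)$. Let $l\in\{0,\dots,n\}$ be the largest index with $S_l(x)=\Lambda_l$. For $j>k$, we have $S_j(x)\le t<\Lambda_j$, so that $l\le k$. Let $z_1\ge\cdots\ge z_n$ be the numbers $x_i^2$ in nonincreasing order. If $l\ge1$, then

$$z_l=\Lambda_l-S_{l-1}(x)\ \ge\ \lambda_l\ \ge\ \lambda_{l+1}\ >\ S_{l+1}(x)-\Lambda_l=z_{l+1}.\tag{2.3}$$

Let $J$ be the set of indices of the $l$ largest numbers $x_i^2$, with $J=\varnothing$ if $l=0$. Suppose that $v\in\mathbb R^n$ vanishes on $J$ and that $\varepsilon>0$ is small. By the strict inequality in (2.3), the $l$ largest squared coordinates of $x\pm\varepsilon v$ are those of $x$. Hence $S_j(x\pm\varepsilon v)=S_j(x)$ for $j\le l$. For $j>l$, the strict inequalities $S_j(x)<\Lambda_j$ persist by continuity. Therefore,

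$$x\pm\varepsilon v\in K(\lambda).$$

Now consider the span of orthonormal eigenvectors of $B$ belonging to $b_1,\dots,b_{k+1}$. Its dimension exceeds $\operatorname{card}J=l$, so it contains a unit vector $v$ vanishing on $J$. This vector satisfies $\langle Bv,v\rangle\ge b_{k+1}$. By the parallelogram identity,

$$\|x+\varepsilon v\|^2+\|x-\varepsilon v\|^2=2t+2\varepsilon^2.\tag{2.4}$$

Combining (2.2) and (2.4), we obtain

$$\Psi(x+\varepsilon v)+\Psi(x-\varepsilon v)\ \ge\ 2\Psi(x)+2\varepsilon^2\bigl(\langle Bv,v\rangle-b_{k+1}\bigr)\ \ge\ 2\Psi(x).$$

Hence both points $x\pm\varepsilon v$ maximize $\Psi$. By (2.4), one of them has larger norm than $x$, which is a contradiction. $\square$

The form $B$ is allowed to be indefinite. This is what permits an exact representation of the covariance in the following theorem.

**Theorem 1.** *Let $C$ be a positive trace class operator on $H$ with eigenvalues $(\lambda_j)$, and let $e$ be an orthonormal basis of $H$. Then there is a symmetric random vector $X$ with covariance $C$ such that, almost surely,*

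$$\|X\|^2=\operatorname{tr}C\qquad\text{and}\qquad S_k(X,e)\le\Lambda_k\quad\text{for every }k\ge1.\tag{2.5}$$

*If $H$ is finite-dimensional, then $X$ can be chosen to take finitely many values.*

**Proof.** We use $e$ to identify $H$ with $\mathbb R^n$ or $\ell_2$. It suffices to obtain the inequalities in (2.5). Indeed, they imply $\|X\|^2\le\operatorname{tr}C$, while $\mathbb E\|X\|^2=\operatorname{tr}C$.

Let $H=\mathbb R^n$. The set

$$\mathcal K:=\operatorname{conv}\{xx^{\top}:x\in K(\lambda)\}$$

is a compact convex set of symmetric matrices. Let $B$ be any symmetric matrix, with eigenvalues $b_1\ge\cdots\ge b_n$. Denote by $P_k$ the orthogonal projection onto the span of the first $k$ eigenvectors of $C$. Ky Fan's maximum principle (see Bhatia [2]) gives $\operatorname{tr}(BP_k)\le b_1+\cdots+b_k$. With $\lambda_{n+1}=0$, Proposition 1 yields

$$\operatorname{tr}(BC)=\sum_{k=1}^n(\lambda_k-\lambda_{k+1})\operatorname{tr}(BP_k)\le\sum_{j=1}^n b_j\lambda_j\le\max_{M\in\mathcal K}\operatorname{tr}(BM).$$

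Thus no hyperplane strictly separates $C$ from $\mathcal K$, and so $C\in\mathcal K$. Write $C=\sum_r p_r\,x^{(r)}x^{(r)\top}$ as a finite convex combination with $x^{(r)}\in K(\lambda)$. The law which puts mass $p_r/2$ on each of $\pm x^{(r)}$ has the required properties.

Let $H=\ell_2$. Denote by $C_n$ the upper left $n\times n$ corner of $C$. By the min-max principle, its $j$th eigenvalue is at most $\lambda_j$. Hence there is a symmetric random vector $X^{(n)}$ in $\mathbb R^n\subset\ell_2$, with covariance $C_n$, which takes its values in the closed bounded set

$$K:=\{x\in\ell_2:S_k(x)\le\Lambda_k\text{ for every }k\}.$$

Furthermore,

$$\sup_n\ \mathbb E\sum_{i>N}\bigl(X_i^{(n)}\bigr)^2\le\sum_{i>N}C_{ii}\longrightarrow0\qquad\text{as }N\to\infty.$$

Together with boundedness, this implies that the laws of the $X^{(n)}$ are tight in $\ell_2$ (see Parthasarathy [11], Chapter VI). Any weak limit point is symmetric and carried by $K$. The functions $x\mapsto x_ix_j$ are continuous and bounded on $K$, so the limit has covariance $C$. $\square$

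**Remarks.**

- Taking expectations in (2.5) recovers Schur's inequalities $\sum_{i\in J}\langle Ce_i,e_i\rangle\le\Lambda_{\operatorname{card}J}$.
- None of the bounds in (2.5) can be lowered. For $e=u$, every $X$ with covariance $C$ satisfies $\mathbb E\,S_k(X,u)\ge\Lambda_k$.
- Theorem 1 also holds for the coefficients with respect to a Parseval frame $(e_i)$. The map $V:x\mapsto(\langle x,e_i\rangle)_i$ is an isometry, so $VCV^*$ has the same nonzero eigenvalues as $C$. A centered random vector with covariance $VCV^*$ lies almost surely in $V(H)$.

Theorem 1 can be applied to each realization of a given source. This transfers all $m$-term errors from the Karhunen–Loève basis to any other basis.

**Theorem 2.** *Let $X$ be a centered square integrable random vector in $H$ with covariance $C$ and Karhunen–Loève basis $u$. Let $e$ be any orthonormal basis. On an extension of the probability space, there is a symmetric random vector $\widetilde X$ with covariance $C$ such that, almost surely,*

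$$\|\widetilde X\|=\|X\|\qquad\text{and}\qquad\sigma_m(\widetilde X,e)\ge\sigma_m(X,u)\quad\text{for every }m.\tag{2.6}$$

**Proof.** For $y\in H$, the operator

$$C_y:=\sum_j\langle y,u_j\rangle^2\,u_j\otimes u_j$$

is positive and has trace $\|y\|^2$. The sum of its $k$ largest eigenvalues is $S_k(y,u)$.

Let $\mathcal M$ be the Polish space of Borel probability measures on $H$, with the weak topology. Let $A\subset H\times\mathcal M$ consist of the pairs $(y,\mu)$ such that $\mu$ is symmetric, has covariance $C_y$ and is carried by

$$\{x:\|x\|=\|y\|,\ S_k(x,e)\le S_k(y,u)\text{ for every }k\}.$$

Along a convergent sequence in $A$, all the measures are carried by a fixed ball. Each of the defining conditions therefore passes to the limit, and $A$ is closed. By Theorem 1, the projection of $A$ onto $H$ is all of $H$.

The Jankov–von Neumann theorem (Kechris [7], Theorem 18.1) now provides a universally measurable map $y\mapsto\mu_y$ with $(y,\mu_y)\in A$ for every $y$. Let $\widetilde X$ have conditional law $\mu_X$ given $X$. Then $\widetilde X$ is symmetric, and (2.6) follows from (1.1). Since $u$ diagonalizes $C$, the covariance of $\widetilde X$ is

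$$\mathbb E\,C_X=\sum_j\langle Cu_j,u_j\rangle\,u_j\otimes u_j=C.\qquad\square$$

We can now solve the minimax problem. Given a set $\mathcal N$ of probability measures on $[0,\infty)$, let $\mathcal P(C,\mathcal N)$ be the class of centered random vectors with covariance $C$ whose norm has its law in $\mathcal N$.

**Theorem 3.** *Let $C$ be a positive trace class operator with Karhunen–Loève basis $u$. Let $e$ be an orthonormal basis and let $m\ge1$.*

*(a) For every $\mathcal N$ with $\mathcal P(C,\mathcal N)\ne\varnothing$ and every nondecreasing $w:[0,\infty)\to[0,\infty)$,*

$$\sup_{X\in\mathcal P(C,\mathcal N)}\mathbb E\,w\bigl(\sigma_m(X,u)\bigr)\le\sup_{X\in\mathcal P(C,\mathcal N)}\mathbb E\,w\bigl(\sigma_m(X,e)\bigr).$$

*(b) We have*

$$R_m(C,e)\ge R_m(C,u)=\sum_{j>m}\lambda_j.\tag{2.7}$$

*(c) Suppose that $\dim H=n>m$ is finite, $C$ is invertible and $\lambda_m>\lambda_{m+1}$. Then equality holds in (2.7) if and only if $m$ of the vectors $e_i$ span the spectral subspace belonging to $\lambda_1,\dots,\lambda_m$.*

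**Proof.** (a) If $X$ belongs to $\mathcal P(C,\mathcal N)$, then so does the vector $\widetilde X$ of Theorem 2. The assertion follows from (2.6).

(b) Keeping the coefficients of $m$ leading eigenvectors shows that $R_m(C,u)\le\sum_{j>m}\lambda_j$. For any basis $e$, including $u$, the vector of Theorem 1 satisfies $\sigma_m(X,e)^2\ge\sum_{j>m}\lambda_j$ almost surely.

(c) Sufficiency follows by keeping the $m$ coefficients in question. For necessity, work in the coordinates given by $e$, and let $P$ be the projection onto the spectral subspace. Let $s$ be the sum of the $m$ largest diagonal entries of $P$. If the subspace is not spanned by basis vectors, then $s<m$.

For $0<\alpha\le\lambda_m-\lambda_{m+1}$, write $C=C'+C''$ with $C'':=\alpha P+\lambda_nI$. The operator $C'$ is positive, and its $m$ largest eigenvalues sum to $\Lambda_m-m\alpha-m\lambda_n$. Let $X'$ be the vector provided by Theorem 1 for $C'$.

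Next, put $\rho_{ij}:=C''_{ij}/(C''_{ii}C''_{jj})^{1/2}$. Since $\lambda_n>0$, we can choose $\alpha$ so small that $\sum_{i<j}|\rho_{ij}|\le1$. Let $\eta\in\{-1,1\}^n$ have density $1+\sum_{i<j}\rho_{ij}\eta_i\eta_j$ with respect to the uniform law. Then $X''_i:=(C''_{ii})^{1/2}\eta_i$ defines a symmetric vector with covariance $C''$, and $S_m(X'')=\alpha s+m\lambda_n$.

Let $X$ be $\sqrt2X'$ or $\sqrt2X''$, according to an independent fair coin. Its covariance is $C$, and

$$\mathbb E\,S_m(X)=\mathbb E\,S_m(X')+\mathbb E\,S_m(X'')\le\Lambda_m-\alpha(m-s)<\Lambda_m.$$

Hence $R_m(C,e)>\sum_{j>m}\lambda_j$. $\square$

**Example** (*Brownian covariance*). Let $H=L^2([0,1])$ and let $C$ have the kernel $\min\{s,t\}$. Then $\lambda_j=\pi^{-2}(j-1/2)^{-2}$. For every orthonormal basis $e$, Theorem 1 gives a process with this covariance such that, almost surely and for all $m$ at once,

$$\sigma_m(X,e)^2\ge\frac1{\pi^2}\sum_{j>m}\frac1{(j-1/2)^2}.$$

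The right-hand side is the minimax risk, and it is asymptotic to $1/(\pi^2m)$. Thus no choice of basis, followed by adaptive selection of coefficients, can guarantee any improvement over linear Karhunen–Loève truncation on the basis of the covariance alone.

For Gaussian $X$, Theorem 2 establishes a pathwise form of (1.2) in which the vector on the right is replaced by one with the same covariance and the same norm. The conjecture would follow if $\widetilde X$ could be chosen Gaussian. We do not know whether this is possible.

## 3. Examples

### 3.1. Uniformly bounded orthonormal systems

The first inequality in (2.5) involves only the operator norm of $C$. This allows us to drop the trace class assumption.

**Theorem 4.** *(a) Let $G=(G_{ij})$ be a finite or countably infinite real symmetric matrix with $0\le G\le I$. Then there are random variables $X_i$ with*

$$|X_i|\le1\qquad\text{and}\qquad\mathbb E\,X_iX_j=G_{ij}\quad\text{for all }i,j.$$

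*(b) Let $[0,1]$ be the disjoint union of measurable sets $E$ and $F$, with $|F|>0$. Let $(f_i)$ be real functions in $L^2(E)$ satisfying*

$$\Bigl\|\sum_ic_if_i\Bigr\|_{L^2(E)}^2\le\sum_ic_i^2\tag{3.1}$$

*for every finitely supported sequence $(c_i)$. Then there is an orthonormal system $(\phi_i)$ in $L^2([0,1])$ with*

$$\phi_i=f_i\ \text{ on }E\qquad\text{and}\qquad|\phi_i|\le|F|^{-1/2}\ \text{ on }F.$$

*The bounds $1$ and $|F|^{-1/2}$ are best possible.*

**Proof.** (a) For a finite matrix, Theorem 1 gives a vector with covariance $G$ and $\max_iX_i^2\le\lambda_1\le1$. For an infinite matrix, apply this to each upper left corner and extend the vectors by zeros. Their laws have a weak limit point on the compact metrizable space $[-1,1]^{\mathbb N}$. This limit has the required second moments.

(b) By (3.1), the matrix $G_{ij}:=\delta_{ij}-\int_Ef_if_j\,dt$ satisfies $0\le G\le I$. The probability space $(F,dt/|F|)$ is nonatomic, so it carries a sequence $(X_i)$ with the law obtained in (a). Put $\phi_i:=|F|^{-1/2}X_i$ on $F$. Then $\int_F\phi_i\phi_j\,dt=G_{ij}$, which proves orthonormality.

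Optimality follows by taking $G_{11}=1$ in (a) and $f_1=0$ in (b). $\square$

Condition (3.1) is necessary for the existence of any orthonormal extension. Hence a uniformly bounded sequence which has an orthonormal extension also has a uniformly bounded one.

### 3.2. Ellipsoids

Let $u$ be an orthonormal basis of $H$, let $a_1\ge a_2\ge\cdots>0$, and consider

$$\mathcal E:=\Bigl\{x\in H:\sum_ja_j^{-2}\langle x,u_j\rangle^2\le1\Bigr\}.$$

For such classes, Donoho's optimality principle [3] holds without any loss, either in the constant or in the number of terms.

**Proposition 2.** *For every orthonormal basis $e$ and every $y\in\mathcal E$, there is $x\in\mathcal E$ such that $\|x\|=\|y\|$ and $\sigma_m(x,e)\ge\sigma_m(y,u)$ for every $m$. In particular, for $m<\dim H$,*

$$\min_e\ \sup_{x\in\mathcal E}\sigma_m(x,e)^2=\sup_{x\in\mathcal E}\sigma_m(x,u)^2=\sup_{l>m}\frac{l-m}{\sum_{j\le l}a_j^{-2}},\tag{3.2}$$

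*where $l$ ranges over integers not exceeding $\dim H$.*

**Proof.** Apply Theorem 1 to the operator $C_y$ from the proof of Theorem 2. Almost every realization of the resulting vector $X$ has the required norm and errors. Moreover,

$$\mathbb E\sum_ja_j^{-2}\langle X,u_j\rangle^2=\sum_ja_j^{-2}\langle y,u_j\rangle^2\le1.$$

Hence $X\in\mathcal E$ with positive probability. This proves the first assertion and the first equality in (3.2).

The second equality is due to Stepanets [14], and we recall the argument. Let $x\in\mathcal E$, and let $(z_j)$ be the nonincreasing rearrangement of $(\langle x,u_j\rangle^2)$. Put $\delta_l:=z_l-z_{l+1}$ and $A_l:=\sum_{j\le l}a_j^{-2}$. Since $(a_j^{-2})$ is nondecreasing,

$$\sum_l\delta_lA_l=\sum_ja_j^{-2}z_j\le1,\qquad\text{while}\qquad\sigma_m(x,u)^2=\sum_{l>m}\delta_l\,(l-m).$$

This gives the upper bound. The vectors $A_l^{-1/2}(u_1+\cdots+u_l)$ give the lower bound. $\square$

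For instance, let $\mathcal E\subset L^2([0,1])$ consist of the absolutely continuous functions with $x(0)=0$ and $\int_0^1x'(t)^2\,dt\le1$. Then $a_j^{-1}=\pi(j-1/2)$ and $A_l=\pi^2l(4l^2-1)/12$. Therefore,

$$\min_e\ \sup_{x\in\mathcal E}\sigma_m(x,e)^2=\max_{l>m}\frac{12\,(l-m)}{\pi^2\,l\,(4l^2-1)}=\frac{4+o(1)}{9\pi^2m^2}\qquad\text{as }m\to\infty.$$

### 3.3. Binary vectors and cuts

For $\lambda=(1,\dots,1)$, the set $K(\lambda)$ is the cube, and Proposition 1 reads

$$\max_{x\in[-1,1]^n}\langle Bx,x\rangle\ge\sum_jb_j^+.\tag{3.3}$$

Rounding to signs gives two further sharp statements.

**Proposition 3.** *(a) Let $G$ be a correlation matrix whose eigenvalues lie in an interval of length one. Then $G$ is the covariance matrix of a symmetric random vector in $\{-1,1\}^n$. No larger length works for all $n$.*

*(b) Consider a graph with real edge weights and no loops. Let $W$ be its total weight, and let $\mathcal A$ be the sum of the absolute values of the eigenvalues of its weighted adjacency matrix $A$. Then the graph has a cut of weight at least*

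$$\frac W2+\frac{\mathcal A}8.\tag{3.4}$$

*For complete graphs of odd order with unit weights, (3.4) is the weight of a maximum cut.*

**Proof.** (a) Suppose that $aI\le G\le(a+1)I$. Theorem 1 gives a symmetric vector $X\in[-1,1]^n$ with covariance $G-aI$. Given $X$, choose independent signs $\eta_i$ with means $X_i$. Then $\mathbb E\,\eta_i\eta_j=G_{ij}$ for $i\ne j$, and $\mathbb E\,\eta_i^2=1=G_{ii}$.

For sharpness, let $n\ge3$ be odd and let all off-diagonal entries of $G$ equal $-1/(n-1)$. The eigenvalues are $0$ and $n/(n-1)$. A centered vector with this covariance has coordinate sum zero, which is impossible for an odd number of signs.

(b) The cut associated with $\eta\in\{-1,1\}^n$ has weight $W/2-\langle A\eta,\eta\rangle/4$. Since $A$ has zero diagonal, $x\mapsto-\langle Ax,x\rangle$ is affine in each coordinate. Its maximum over the cube is therefore attained at a vertex. Since $\operatorname{tr}A=0$, the positive eigenvalues of $-A$ sum to $\mathcal A/2$. Now (3.4) follows from (3.3).

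For the complete graph of odd order $n$, we have $W=n(n-1)/2$ and $\mathcal A=2(n-1)$. Then (3.4) equals $(n^2-1)/4$, which is the size of a maximum cut. $\square$

The quantity $\mathcal A$ is the *energy* of the graph. Its use for cuts is due to Räty and Tomon [13], who obtained the bound $W/2+c\,\mathcal A/\log W$ for multigraphs by semidefinite programming. The point of (3.4) is that its constant is exact.

## References

[1] Beck, J. and Fiala, T. (1981). "Integer-making" theorems. *Discrete Appl. Math.* **3** 1–8.

[2] Bhatia, R. (1997). *Matrix Analysis*. New York: Springer.

[3] Donoho, D.L. (1993). Unconditional bases are optimal bases for data compression and for statistical estimation. *Appl. Comput. Harmon. Anal.* **1** 100–115.

[4] Gao, M., Ji, Z. and Liu, C. (2026). A correlation-gap bound for nonlinear Gaussian PCA. arXiv:2607.15035.

[5] Kashin, B.S. (2022). An observation on the Gram matrices of systems of uniformly bounded functions and a problem of Olevskii. *Russian Math. Surveys* **77**.

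[6] Kashin, B.S. and Szarek, S.J. (2003). On the Gram matrices of systems of uniformly bounded functions. *Proc. Steklov Inst. Math.* **243**.

[7] Kechris, A.S. (1995). *Classical Descriptive Set Theory*. New York: Springer.

[8] Litvak, A.E. and Tikhomirov, K. (2018). Order statistics of vectors with dependent coordinates, and the Karhunen–Loève basis. *Ann. Appl. Probab.* **28** 2083–2104.

[9] Mallat, S. and Zeitouni, O. (2011). A conjecture concerning optimality of the Karhunen–Loève basis in nonlinear reconstruction. arXiv:1109.0489.

[10] Olevskii, A.M. (1975). *Fourier Series with Respect to General Orthogonal Systems*. Berlin: Springer.

[11] Parthasarathy, K.R. (1967). *Probability Measures on Metric Spaces*. New York: Academic Press.

[12] Pietsch, A. (1974). $s$-numbers of operators in Banach spaces. *Studia Math.* **51** 201–223.

[13] Räty, E. and Tomon, I. (2024). Large cuts in hypergraphs via energy. Preprint.

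[14] Stepanets, A.I. (2001). Approximation characteristics of spaces $S^p_\varphi$. *Ukrainian Math. J.* **53**.

[15] Stesin, M.I. (1975). Aleksandrov diameters of finite-dimensional sets and classes of smooth functions. *Dokl. Akad. Nauk SSSR* **220**.

[16] Subag, E. (2021). Following the ground states of full-RSB spherical spin glasses. *Comm. Pure Appl. Math.* **74**.
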